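\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.41cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}
\def\bbQ{\mathbb{Q}}
\def\dd{\mathrm{d}}
\def\id{\mathrm{id}}
\def\Diff{\mathrm{Diff}}
\def\Inv{\mathrm{Inv}}
\def\Wh{\mathrm{Wh}}
\def\Fl{\mathrm{Fl}}
\def\LL{\mathcal{L}}
\def\GG{\mathcal{G}}
\def\PP{\mathcal{P}}
\def\Spl{\mathcal{S}}
\def\VV{\mathcal{V}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\sk{\vspace{2mm}}

\title{The homotopy type of the space of\\ globally hyperbolic Lorentzian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

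\begin{document}

\maketitle

\begin{abstract}
\noindent This paper determines the weak homotopy type of the space of globally hyperbolic metrics on an arbitrary connected manifold, in the compact-open $C^\infty$-topology. If the Cauchy surfaces are non-compact, the inclusion into the space of all time-oriented Lorentzian metrics is a weak equivalence. If they are compact, the components are classified by a time-orientation and an invertible cobordism, and each of them is a classifying space of a pseudo-isotopy group. The compactly supported globally hyperbolic perturbations of any spacetime are shown to form a space that is weakly equivalent to the group of compactly supported pseudo-isotopies of a Cauchy surface. For four-dimensional Minkowski spacetime this is the diffeomorphism group of the $4$-disk relative to its boundary. On $\bbR\times S^3$, connectedness up to time reversal is equivalent to the smooth four-dimensional Schoenflies conjecture. The results are applied to the classification of paracausal deformations.
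\end{abstract}

\tableofcontents

\section{\label{sec:intro}Introduction and summary}
The Riemannian metrics on a manifold form a convex set. The time-oriented Lorentzian metrics form a space $\LL(M)$ which is homotopy equivalent to the space of unit vector fields, so its topology is a matter of obstruction theory. For general relativity and quantum field theory the relevant space is the subspace $\GG(M)\subseteq\LL(M)$ of {\em globally hyperbolic} metrics. Deformations within this class are used to transport states \cite{FNW}, to define the relative Cauchy evolution \cite{BFV,FV} and to construct M{\o}ller isomorphisms \cite{MMV}. Global hyperbolicity is neither a local nor a convex condition, and this leads to a basic problem: When can two globally hyperbolic metrics be deformed into each other through such metrics, and, more generally, what is the homotopy type of $\GG(M)$?
\sk

We solve this problem for every connected manifold $M$ (cf.\ Theorem \ref{theo:main}). If $\GG(M)$ is non-empty, then $M\cong\bbR\times\Sigma$, and the answer depends on whether $\Sigma$ is compact. For non-compact $\Sigma$, the inclusion $\GG(M)\to\LL(M)$ is a weak homotopy equivalence. For compact $\Sigma$, the space $\GG(M)$ is governed by cobordism and pseudo-isotopy theory. We also determine the space $\PP(M,g)$ of compactly supported globally hyperbolic perturbations of any $g\in\GG(M)$, which is the domain of the relative Cauchy evolution.
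\sk

Global hyperbolicity is known to be stable in the fine topologies \cite{Geroch,BM}, and spacetimes with oriented-diffeomorphic Cauchy surfaces are linked by chains of Cauchy embeddings \cite[Proposition~6.2]{FV}. It is also known that $M$ need not determine its Cauchy surface, see e.g.\ \cite{CN}. The results closest to ours are due to S\'anchez \cite{Sanchez} and to Moretti, Murro and Volpe \cite{MMV}. S\'anchez shows that the globally hyperbolic metrics adapted to one {\em fixed} splitting $\bbR\times\Sigma$ form a path connected, though non-convex, set. Moretti, Murro and Volpe call two metrics {\em paracausally related} if a finite chain of light cone inclusions joins them. They give criteria for this relation and raise the problem of classifying related metrics. We go beyond these works in three respects: (1)~No splitting is fixed, and we obtain a complete invariant for deformations. (2)~We determine the whole weak homotopy type, which turns out to be highly non-trivial already for perturbations of four-dimensional Minkowski spacetime. (3)~We classify compactly supported paracausal deformations and, for compact $\Sigma$, the closures of all paracausal classes. We do {\em not} classify the paracausal classes themselves when no support condition is imposed, cf.\ Remark \ref{rem:winding}.
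\sk

Part of our method resembles an argument of Benini, Perin and Schenkel \cite[Lemma~3.2]{BPS}. To extract a multiplication from a prefactorization algebra, they choose a Cauchy surface and then show that the category of choices is connected, because any two choices have a common refinement. We work with whole compact families of choices, which gives contractibility instead of connectedness, and we do so in both directions. The Cauchy surfaces of a fixed metric form a contractible space. So do the metrics with a fixed Cauchy surface or a fixed time-like flow, a common refinement being now a metric with narrower light cones. A metric can therefore be traded for a hypersurface or a flow, and no Lorentzian geometry remains. The topological tools are classical. They are Cerf's description of pseudo-isotopies by gradient-like data \cite{Cerf70}, the infinite repetition argument of Mazur and Stallings \cite{Mazur,Stallings}, and Gromov's theorem on directed embeddings \cite{Gromov,EM}.
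\sk

The paper is organized as follows. Section \ref{sec:prel} collects the required facts on light cones and from differential topology. In Section \ref{sec:compact} we treat compact Cauchy surfaces by comparing $\GG(M)$ with a space of hypersurfaces, see Theorem \ref{theo:compact}. In Section \ref{sec:noncompact} we treat non-compact Cauchy surfaces, see Theorem \ref{theo:noncompact}. The main step there is to reach a metric with a prescribed time-like flow as a limit of pullbacks along diffeomorphisms. In Section \ref{sec:perturbations} we compare $\PP(M,g)$ with a space of flows, see Theorem \ref{theo:perturbations}. Section \ref{sec:classification} states the resulting classification, applies it to paracausal deformations and works out examples in spacetime dimension at most four.

\section{\label{sec:prel}Preliminaries}
\subsection{Lorentzian geometry}
Throughout, $M$ is a connected smooth manifold without boundary of dimension $n\geq 2$. A {\em metric} is a smooth Lorentzian metric of signature $(-+\cdots+)$ together with a time-orientation. It is {\em globally hyperbolic} if it has a {\em Cauchy surface}, i.e.\ a subset which every inextensible time-like curve meets exactly once. A {\em compact family} is a continuous map from a compact Hausdorff space, whose points we denote by $k$.

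\begin{defi}
We write $\LL(M)$ for the space of all metrics with the compact-open $C^\infty$-topology, and $\GG(M)\subseteq\LL(M)$ for the subspace of globally hyperbolic ones. For $g\in\GG(M)$, we write $\PP(M,g)$ for the set of those $g'\in\GG(M)$ which agree with $g$, including the time-orientation, outside some compact set.
\end{defi}

Spaces defined by a support condition, such as $\PP(M,g)$, carry the colimit topology over an exhaustion by compact sets. A compact family in such a space has a common compact support.
\sk

Fix a complete Riemannian metric on $M$. Relative to it, each $g\in\LL(M)$ has exactly one negative eigenvalue at every point. The future directed unit eigenvector $X_g$ is a complete time-like vector field which depends continuously on $g$. The map $g\mapsto X_g$ is a homotopy equivalence from $\LL(M)$ to the space of unit vector fields.
\sk

A smooth function $t$ is {\em temporal} if $\dd t(v)>0$ for all future directed causal vectors $v$. It is {\em Cauchy temporal} if, in addition, it increases from $-\infty$ to $+\infty$ along every inextensible future directed causal curve. We use the following results of Bernal and S\'anchez \cite{BS05,BS06}. A metric is globally hyperbolic if and only if it has a Cauchy temporal function $t$. In that case there is a {\em splitting} $M\cong\bbR\times\Sigma$ in which $t$ is the first projection and $\partial_t$ is future time-like. Every smooth space-like Cauchy surface is the zero set of a Cauchy temporal function.

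Conversely, each product $\bbR\times\Sigma$ carries the globally hyperbolic metric $-\dd t^2+h$, with $h$ a complete Riemannian metric on $\Sigma$. Since $\Sigma$ is compact if and only if $H_{n-1}(M;\bbZ/2)\neq 0$, compactness of Cauchy surfaces depends only on $M$.
\sk

We write $g'\preceq g$ if every future directed causal vector of $g'$ is future directed causal for $g$. If $X$ is future time-like for $g$ and $\lambda\geq 0$ is a smooth function, we put
\begin{equation}\label{eqn:narrow}
N_\lambda(g,X)\,:=\,g+\lambda\,\Big(g-\frac{g(X,\cdot)\otimes g(X,\cdot)}{g(X,X)}\Big)\quad.
\end{equation}
The bracket is positive semi-definite with kernel $\bbR X$. Hence $N_\lambda(g,X)\preceq g$ is a metric for which $X$ is future time-like. The next lemma provides our common refinements. For pairs of metrics, its content is essentially found in \cite{MMV}.

\begin{lem}\label{lem:cones}
\begin{itemize}
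\item[(i)] If $g'\preceq g$, then $(1-s)\,g+s\,g'$ is a metric $\preceq g$, for all $s\in[0,1]$. If moreover $g$ is globally hyperbolic, then so are all these metrics.
\item[(ii)] Let $(g_k,g_k',X_k)$ be a compact family such that $X_k$ is future time-like for $g_k$ and for $g_k'$. Then there is a function $\lambda$ with $N_\lambda(g_k,X_k)\preceq g_k'$ for all $k$.
\item[(iii)] Let $g_k$ be a compact family with a common future time-like vector field $X$. Then there is a metric $g_\ast$, for which $X$ is future time-like, with $g_\ast\preceq g_k$ for all $k$. If all $g_k$ agree outside a compact set, then $g_\ast$ can be chosen to agree with them outside a compact set.
\end{itemize}
\end{lem}
\begin{proof}
(i): A future time-like vector $X$ of $g'$ is future time-like for $g$, and $g(v,v)>0$ implies $g'(v,v)>0$. The convex combination is thus negative on $X$ and positive on all $g$-space-like vectors. So it is Lorentzian, and when time-oriented by $X$ it is $\preceq g$. A Cauchy temporal function for $g$ is also one for every metric $\preceq g$.

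(ii): As the constant $\lambda$ tends to infinity, the future cone of \eqref{eqn:narrow} shrinks to the ray of $X_k$, uniformly in $k$ and on compact subsets of $M$. Any smooth function which is locally large enough will therefore do.

(iii): Fix a parameter $k_0$ and use (ii) to find $g_\ast=N_\lambda(g_{k_0},X)$. If all $g_k$ agree outside a compact set $K$, multiply $\lambda$ by a compactly supported function with values in $[0,1]$ that equals $1$ on $K$.
\end{proof}

\begin{lem}\label{lem:temporal}
\begin{itemize}
\item[(i)] Suppose that $\dd t(X)>0$. At each point, the metrics for which $t$ is temporal and $X$ is future time-like form a non-empty convex set.
\item[(ii)] Let $t$ be temporal for $g$. Suppose that $t$ is proper, or that $(g,t)$ agrees outside a compact set with a pair $(g_0,t_0)$ in which $t_0$ is Cauchy temporal for $g_0$. Then $t$ is Cauchy temporal for $g$.
\end{itemize}
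\end{lem}
\begin{proof}
(i): The conditions say that $g(X,X)<0$ and that $g$ is positive definite on $\ker\dd t$. They are convex and force Lorentzian signature.

(ii): On a compact set $K'$ we have $\dd t(v)\geq c\,|v|$ for future directed causal $v$, with $c>0$. As $t$ is bounded on $K'$, the part of a causal curve lying in $K'$ has finite Riemannian length. Taking for $K'$ a neighborhood of a given compact set $K$, we see that an inextensible causal curve leaves $K$ for good in both directions. Apply this to $K=t^{-1}[a,b]$ in the first case, and to the exceptional compact set in the second.
\end{proof}

\subsection{Differential topology}
The following lemma turns contractibility of spaces of choices into weak equivalences. Weakly contractible spaces are non-empty by convention.

\begin{lem}\label{lem:choices}
Let $E\subseteq A\times B$ be open, and suppose that all fibers of both projections $A\leftarrow E\to B$ are weakly contractible. Then both projections are weak equivalences. The same holds if $A$ and $B$ are colimits of sequences of closed inclusions of metrizable spaces $A_i$ and $B_i$, and $E$ is the colimit of the open subsets $E\cap(A_i\times B_i)\subseteq A_i\times B_i$.
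\end{lem}
\begin{proof}
Consider a homotopy $D^j\times[0,1]\to B$ and a lift to $E$ at time $0$. Keeping the $A$-coordinate fixed extends the lift for a short time, by openness and compactness. (In the second case all maps factor through a finite stage.) So $E\to B$ is a Serre microfibration. A Serre microfibration with weakly contractible fibers is a Serre fibration \cite[Lemma~2.2]{Weiss}, and hence a weak equivalence. The other projection is treated in the same way.
\end{proof}

For a compact manifold $N$, let $\Diff_\partial(N)$ be the group of diffeomorphisms fixing the boundary. The {\em pseudo-isotopy group} $C(N)$ consists of the diffeomorphisms of $[0,1]\times N$ which fix $\{0\}\times N\,\cup\,[0,1]\times\partial N$ pointwise. Its homotopy type does not change if we require its elements to be the identity near this subset and of product form near $\{1\}\times N$. Restriction to $\{1\}\times N$ gives a fiber sequence
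\begin{equation}\label{eqn:Cfibration}
\Diff_\partial([0,1]\times N)\longrightarrow C(N)\longrightarrow\Diff_\partial(N)\quad.
\end{equation}

\begin{defi}\label{def:C}
For a manifold $\Sigma$ without boundary, $\CC(\Sigma)$ is the group of diffeomorphisms of $\bbR\times\Sigma$ which are the identity for $t\ll 0$ and outside $\bbR\times K$, for some compact $K\subseteq\Sigma$, and which have the form $(t,x)\mapsto(t,\varphi(x))$ for $t\gg 0$.
\end{defi}

This is the group of compactly supported pseudo-isotopies. If $\Sigma$ is closed or is the interior of a compact manifold $N$, it is weakly equivalent to $C(\Sigma)$ or $C(N)$, respectively.
\sk

A compact cobordism $W$ from a closed manifold $\Sigma$ to $S$ is {\em invertible} if there is a cobordism $W'$ from $S$ to $\Sigma$ such that $W\cup_S W'$ and $W'\cup_\Sigma W$ are products. We denote by $\Inv(\Sigma)$ the set of invertible cobordisms starting at $\Sigma$, up to diffeomorphisms fixing $\Sigma$. Invertible cobordisms are $h$-cobordisms. For $\dim\Sigma\geq 5$ the converse holds, and Whitehead torsion gives a bijection $\Inv(\Sigma)\cong\Wh(\pi_1\Sigma)$, see \cite{Milnor,HJ}.

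\begin{lem}\label{lem:zoom}
Let $S$ be a closed manifold. The following groups are contractible in the compact-open $C^\infty$-topology:
\begin{itemize}
\item[(i)] the group $\Gamma(S)$ of diffeomorphisms of $\bbR\times S$ which fix $\{0\}\times S$ pointwise and preserve each of its sides;
\item[(ii)] the group of diffeomorphisms of $[0,\infty)\times S$ which fix the boundary pointwise.
\end{itemize}
\end{lem}
\begin{proof}
Write such a diffeomorphism as $(t,x)\mapsto(t\,a(t,x),b(t,x))$ with $a>0$ smooth. Its conjugate by the dilation of $t$ by $s\in(0,1]$ is $(t,x)\mapsto(t\,a(st,x),b(st,x))$. This formula extends continuously to $s=0$, where it gives $(t\,a(0,x),x)$. Diffeomorphisms of the latter form make up a convex set.
\end{proof}

\section{\label{sec:compact}From metrics to hypersurfaces}
In this section $M=\bbR\times\Sigma$ with $\Sigma$ closed and connected. We proceed in two steps. First we replace each metric by a Cauchy surface, and then we compute the homotopy type of the resulting space of hypersurfaces.

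\subsection{Spaces of choices}
Let $g\in\GG(M)$. Its Cauchy temporal functions are proper, so its inextensible future directed causal curves all run from one and the same end of $M$ to the other. Let $\GG^+(M)$ consist of the metrics for which they run to the end $t=+\infty$, and let $\GG^-(M)$ be its complement in $\GG(M)$. Reversing the time-orientation exchanges these two spaces.

\begin{defi}
A closed hypersurface $S\subset M$ is {\em splitting} if there is a diffeomorphism $\bbR\times S\to M$ whose restriction to $\{0\}\times S$ is the inclusion. We write $\Spl(M)$ for the space of splitting hypersurfaces with the $C^\infty$-topology.
\end{defi}

Splitting hypersurfaces are connected and separate the two ends. Hypersurfaces $S'$ close to $S$ are graphs over $S$ in a tubular neighborhood. Hence there are diffeomorphisms $\psi_{S'}$ of $M$, supported in a fixed compact set and depending continuously on $S'$, such that
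\begin{equation}\label{eqn:localsection}
\psi_{S'}(S)=S'\quad,\qquad\psi_S=\id\quad.
\end{equation}
The next observation is a special case of a result of \cite{BILY}.

\begin{lem}\label{lem:Cauchy}
Let $g\in\GG(M)$. The smooth space-like Cauchy surfaces of $g$ are precisely the splitting hypersurfaces which are space-like for $g$. The subsets $\GG^\pm(M)\subseteq\GG(M)$ are open.
\end{lem}
\begin{proof}
A smooth space-like Cauchy surface is split by the flow of $X_g$. Conversely, let $S$ be splitting and space-like. Every inextensible causal curve meets $S$, because it joins the two ends. Since $S$ is connected, all future directed causal vectors along $S$ point to the same side. So the curve meets $S$ only once. The side in question decides whether $g$ lies in $\GG^+(M)$ or $\GG^-(M)$. It stays the same for nearby metrics, for which $S$ is still space-like.
\end{proof}

We now consider the open subset
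\begin{equation}\label{eqn:E}
E\,:=\,\big\{(g,S)\in\GG^+(M)\times\Spl(M)\,:\,S\text{ is space-like for }g\big\}\quad.
\end{equation}

\begin{lem}\label{lem:fixedmetric}
The fiber of $E$ over any $g\in\GG^+(M)$ is weakly contractible.
\end{lem}
\begin{proof}
By Lemma \ref{lem:Cauchy}, the fiber is the space of smooth space-like Cauchy surfaces of $g$, and so it is non-empty. Let $S_k$ be a compact family in it. For a given parameter $k_0$, choose a Cauchy temporal function $\tau$ with zero set $S_{k_0}$. For $k$ close to $k_0$, the function $\tau\circ\psi_{S_k}^{-1}$ formed with \eqref{eqn:localsection} is temporal, agrees with $\tau$ outside a compact set and has zero set $S_k$.

Convex combinations of Cauchy temporal functions are Cauchy temporal. If the functions have a common zero set, then they have the same sign everywhere, and the combination has this zero set too. A partition of unity on the parameter space therefore yields a continuous family $\tau_k$ of Cauchy temporal functions with zero sets $S_k$. Fix one further Cauchy temporal function $\tau_\ast$. The zero sets of $(1-s)\,\tau_k+s\,\tau_\ast$ are space-like Cauchy surfaces. They are regular level sets contained in a fixed compact set, so they depend continuously on $(k,s)$. This contracts the family to $\tau_\ast^{-1}(0)$.
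\end{proof}

\begin{lem}\label{lem:fixedsurface}
The fiber of $E$ over any $S\in\Spl(M)$ is weakly contractible.
\end{lem}
\begin{proof}
Identify $(M,S)$ with $(\bbR\times S,\{0\}\times S)$, respecting the labels of the ends. The fiber contains a product metric. Let $g_k$ be a compact family in the fiber. By Lemma \ref{lem:Cauchy}, each orbit of the complete time-like vector field $X_{g_k}$ meets $S$ exactly once, and transversally. Its flow thus defines a continuous family
\begin{equation}
\Phi_k\in\Gamma(S)\quad,\qquad\Phi_k(t,x):=\Fl^{X_{g_k}}_t(0,x)\quad.
\end{equation}
The group $\Gamma(S)$ acts on the fiber by pullback and is contractible by Lemma \ref{lem:zoom}. So the family $g_k$ is homotopic within the fiber to the family $\Phi_k^\ast g_k$, for which $\partial_t$ is a common future time-like vector field. Lemma \ref{lem:cones} (iii) provides a metric $g_\ast\preceq\Phi_k^\ast g_k$, for all $k$. By Lemma \ref{lem:cones} (i), the linear homotopies to $g_\ast$ stay in $\GG^+(M)$. They keep $S$ space-like, because they only narrow the cones.
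\end{proof}

Lemma \ref{lem:choices} now gives the desired comparison.

\begin{propo}\label{propo:GS}
The projections $\GG^+(M)\leftarrow E\to\Spl(M)$ are weak equivalences.
\end{propo}

\subsection{Splitting hypersurfaces and cobordisms}
After reparametrizing $t$, we regard $M$ as the interior of $\overline M:=[0,\infty)\times\Sigma$. For $S\in\Spl(M)$, let $W_S\subset\overline M$ be the compact cobordism between the boundary $\Sigma$ and $S$. The following description is standard in pseudo-isotopy theory, cf.\ \cite{HJ,WJR}. We include its proof.

\begin{propo}\label{propo:S}
The assignment $S\mapsto W_S$ induces a bijection $\pi_0\Spl(M)\cong\Inv(\Sigma)$. The path component of $S$ is weakly equivalent to the classifying space $BC(S)$.
\end{propo}
\begin{proof}
{\em Invertibility:} Choose a slice $\{T\}\times\Sigma$ beyond $S$, and beyond it a slice $S_1$ of a product structure $\bbR\times S\cong M$. Let $W'$ lie between $S$ and $\{T\}\times\Sigma$, and $W''$ between $\{T\}\times\Sigma$ and $S_1$. Both $W_S\cup W'$ and $W'\cup W''$ are products. So $W'$ has a left and a right inverse. These agree, and $W_S$ is invertible. By isotopy extension, its class depends only on the path component of $S$.

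{\em Surjectivity:} Let $W$ be invertible with inverse $W'$. Writing each unit slab as $W\cup W'$ gives $\bbR\times\Sigma\cong\cdots\cup W\cup W'\cup W\cup W'\cup\cdots$. Regrouping this as a union of the products $W'\cup W$ shows that the outgoing boundary $S$ of one copy of $W$ is splitting. The cobordism $W_S$ is $W$ with a collar attached.

{\em Injectivity:} The parts of $\overline M$ beyond $S$ and $S'$ are diffeomorphic to $[0,\infty)\times S$ and $[0,\infty)\times S'$. Hence a diffeomorphism $W_S\cong W_{S'}$ fixing $\Sigma$ extends, after an adjustment near $S$, to a diffeomorphism of $\overline M$. By Lemma \ref{lem:zoom} (ii) this is joined to the identity by a path, which moves $S$ to $S'$ within $\Spl(M)$.

{\em Components:} The space $\Spl(M)$ does not depend on the product structure of $M$, so we may assume that $S=\{1\}\times\Sigma$. The space of collars, i.e.\ of embeddings $e:[0,1]\times\Sigma\to\overline M$ with $e(0,x)=(0,x)$, is contractible \cite{Cerf61}. The map $e\mapsto e(\{1\}\times\Sigma)$ sends it onto the path component of $S$ and has local sections by \eqref{eqn:localsection}. Its fibers are the orbits of the free action of $C(\Sigma)$ by precomposition. It is therefore a universal principal $C(\Sigma)$-bundle.
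\end{proof}

Combining Propositions \ref{propo:GS} and \ref{propo:S}, we obtain the first case of the classification.

\begin{theo}\label{theo:compact}
Let $\Sigma$ be closed and connected, and let $M=\bbR\times\Sigma$. Sending a metric to the cobordism $W_S$ of any of its smooth space-like Cauchy surfaces $S$ defines a bijection $\pi_0\GG^+(M)\cong\Inv(\Sigma)$. The path component of the metric is open in $\GG(M)$ and weakly equivalent to $BC(S)$.
\end{theo}
\begin{proof}
Only openness remains to be shown. It holds because $S$ is a space-like Cauchy surface for all nearby globally hyperbolic metrics, by Lemma \ref{lem:Cauchy}.
\end{proof}

\section{\label{sec:noncompact}From Lorentzian to globally hyperbolic metrics}
In this section $M=\bbR\times\Sigma$ with $\Sigma$ connected and non-compact. Lemma \ref{lem:Cauchy} has no analog here, since a space-like copy of $\Sigma$ need not even be achronal. We use this freedom to deform arbitrary families of metrics into $\GG(M)$.

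We write $D$ for a compact disk of any dimension $\geq 0$. A {\em smooth family of embeddings} $f_p$ is a smooth map whose track $(p,x)\mapsto(p,f_p(x))$ is an embedding. We need the following case of Gromov's parametric $h$-principle for directed embeddings of open manifolds, see \cite[Section~2.4.5]{Gromov} and \cite[Theorems~4.4.1 and~4.5.1]{EM}.

\begin{theo}[Gromov]\label{theo:Gromov}
Let $X_{k,s}$, $(k,s)\in D\times[0,1]$, be a smooth family of nowhere vanishing vector fields on $M$ with $X_{k,0}=\partial_t$. Then there is a smooth family of embeddings $f_{k,s}:\Sigma\to M$, with $f_{k,0}(x)=(0,x)$, such that $X_{k,1}$ is positively transverse to $f_{k,1}$. Here the co-orientation of $f_{k,s}$ is obtained by continuity from that given by $\partial_t$ at $s=0$.
\end{theo}

In the terminology of \cite{EM}, the hyperplanes orthogonal to $X_{k,s}$ for a product Riemannian metric form a family of tangential homotopies of $\{0\}\times\Sigma$. The parametric version of \cite[Theorem~4.4.1]{EM} approximates it by isotopies near a slightly perturbed core of $\Sigma$, which is a polyhedron of positive codimension. One precomposes these with an isotopy that compresses $\Sigma$ into a small neighborhood of the perturbed core.

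\begin{lem}\label{lem:flowbox}
Let $X_k$, $k\in D$, be a smooth family of nowhere vanishing vector fields on $M$. There is a smooth family of open embeddings $\Psi_{k,s}:M\to M$ such that $\Psi_{k,0}=\id$ and $\Psi_{k,1}^\ast X_k$ is a positive multiple of $\partial_t$.
\end{lem}
\begin{proof}
The manifold $M$ has the homotopy type of a complex of dimension at most $n-2$, and the sphere $S^{n-1}$ is $(n-2)$-connected. So any two nowhere vanishing vector fields on $M$ are homotopic. As $D$ is contractible, there is a smooth homotopy $X_{k,s}$ from $\partial_t$ to $X_k$. Let $f_{k,s}$ be given by Theorem \ref{theo:Gromov}.

Positive transversality is a convex condition. We can thus choose vector fields $Y_{k,s}$, defined and smooth near the track of $f$, which are positively transverse to $f_{k,s}$ and satisfy $Y_{k,0}=\partial_t$ and $Y_{k,1}=X_k$. By the tubular neighborhood theorem and compactness of $D\times[0,1]$, there is a smooth positive function $\epsilon$ on $\Sigma$ such that
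\begin{equation}
\Theta_{k,s}(t,x):=\Fl_t^{Y_{k,s}}\big(f_{k,s}(x)\big)
\end{equation}
is a smooth family of open embeddings of $U:=\{|t|<\epsilon(x)\}$ into $M$. Note that $\Theta_{k,0}$ is the inclusion and that $\Theta_{k,1}^\ast X_k=\partial_t$. The open embeddings
\begin{equation}
\sigma_s(t,x):=\Big((1-s)\,t+s\,\tfrac{2}{\pi}\,\epsilon(x)\arctan t\,,\,x\Big)
\end{equation}
lead from the identity to a diffeomorphism $\sigma_1:M\to U$ which preserves the oriented vertical lines. Let $\Psi_{k,s}$ be a smooth concatenation of $\sigma_s$ and $\Theta_{k,s}\circ\sigma_1$.
\end{proof}

Pullback along an open embedding need not preserve global hyperbolicity, whereas pullback along a diffeomorphism does. This is why we need the following approximation.

\begin{lem}\label{lem:diffeos}
Let $\Psi_{k,s}$ be as in Lemma \ref{lem:flowbox}. There is a smooth family of diffeomorphisms $\psi_{k,r}$ of $M$, $r\in[0,\infty)$, with $\psi_{k,0}=\id$, such that on each compact set $\psi_{k,r}=\Psi_{k,1}$ for all $k$ and all large $r$.
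\end{lem}
\begin{proof}
Choose a proper smooth function $\rho:M\to[1,\infty)$ and a smooth function $\beta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_r:=\beta(\rho-r)$, so that $\chi_0=0$. Define an $s$-dependent vector field on $M$ by assigning the vector $\chi_r(x)\,\partial_s\Psi_{k,s}(x)$ to the point $\Psi_{k,s}(x)$, and zero to points outside the image of $\Psi_{k,s}$. It is smooth in all variables and compactly supported, locally uniformly in $r$. Let $\psi_{k,r}$ be its flow from $s=0$ to $s=1$. If $\chi_r(x)=1$, then $s\mapsto\Psi_{k,s}(x)$ is an integral curve, and hence $\psi_{k,r}(x)=\Psi_{k,1}(x)$.
\end{proof}

\begin{theo}\label{theo:noncompact}
Let $\Sigma$ be connected and non-compact, and let $M=\bbR\times\Sigma$. Then the inclusion $\GG(M)\to\LL(M)$ is a weak equivalence.
\end{theo}
\begin{proof}
Let $g_k\in\LL(M)$, $k\in D$, be a continuous family with $g_k\in\GG(M)$ for $k\in\partial D$. We must deform it into $\GG(M)$ through families with the same boundary property. By a partition of unity on $D\times M$, choose vector fields $X_k$ that are smooth in all variables and future time-like for $g_k$. Apply Lemmas \ref{lem:flowbox} and \ref{lem:diffeos}, and put $\psi_{k,\infty}:=\Psi_{k,1}$. The metrics and time-like vector fields
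\begin{equation}
g_{k,r}:=\psi_{k,r}^\ast\,g_k\quad,\qquad X_{k,r}:=\psi_{k,r}^\ast X_k
\end{equation}
depend continuously on $(k,r)\in D\times[0,\infty]$ in the compact-open topology.

Fix a globally hyperbolic product metric $g_{\mathrm{pr}}=-\dd t^2+h$. Since $X_{k,\infty}$ is a positive multiple of $\partial_t$, Lemma \ref{lem:cones} (ii) provides a function $\lambda$ with $N_\lambda(g_{k,\infty},X_{k,\infty})\preceq g_{\mathrm{pr}}$, for all $k$. Consider the homotopy
\begin{equation}
G_{k,r}\,:=\,N_{\frac{r}{1+r}\lambda}\big(g_{k,r},X_{k,r}\big)\quad,\qquad r\in[0,\infty]\quad,
\end{equation}
which starts at $G_{k,0}=g_k$. If $k\in\partial D$ and $r<\infty$, then $G_{k,r}\preceq g_{k,r}$, and $g_{k,r}$ is the pullback of a globally hyperbolic metric along a diffeomorphism. If $r=\infty$, then $G_{k,\infty}\preceq g_{\mathrm{pr}}$, for all $k\in D$. In both cases $G_{k,r}$ is globally hyperbolic by Lemma \ref{lem:cones} (i).
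\end{proof}

\section{\label{sec:perturbations}From perturbations to pseudo-isotopies}
Now let $g\in\GG(M)$ be arbitrary, with compact or non-compact Cauchy surfaces, and fix a splitting $M=\bbR\times\Sigma$ for $g$. The auxiliary choice in this section is a time-like flow.

\begin{defi}
We denote by $\VV$ the space of vector fields $X$ on $M$ which equal $\partial_t$ outside a compact set, and along each of whose orbits $t$ tends to $\pm\infty$ as the flow parameter tends to $\pm\infty$.
\end{defi}

The following lemma is a version of Cerf's description of pseudo-isotopies \cite{Cerf70}.

\begin{lem}\label{lem:V}
The map $\CC(\Sigma)\to\VV$, $\Phi\mapsto\Phi_\ast\partial_t$, is a weak equivalence. Moreover, every $X\in\VV$ is a positive multiple of a vector field in its image.
\end{lem}
\begin{proof}
Let $\DD\supseteq\CC(\Sigma)$ be the group defined as in Definition \ref{def:C}, except that for $t\gg 0$ we allow the form $(t,x)\mapsto(t+\tau(x),\varphi(x))$, with $\tau$ a compactly supported function. The map $\Phi\mapsto\Phi_\ast\partial_t$ sends $\DD$ injectively into $\VV$. Conversely, let $X\in\VV$ and choose $T$ such that $X-\partial_t$ is supported in $\{|t|<T\}$. Every orbit crosses each of the slices $t=\pm T$ exactly once. Hence
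\begin{equation}
\Phi(t,x):=\Fl^X_{t+T}(-T,x)
\end{equation}
is a diffeomorphism with $\Phi_\ast\partial_t=X$. The time needed to get from one slice to the other is a smooth function of $x$ which equals $2T$ outside a compact set, so $\Phi\in\DD$. This time is bounded on compact families in $\VV$. The bijection $\DD\to\VV$ therefore identifies compact families on both sides, and so it is a weak equivalence.

Consider a compact family $\Phi_k\in\DD$, with functions $\tau_k$. Choose a smooth $\beta:\bbR\to[0,1]$ which is $0$ for $t\ll0$ and $1$ for $t\gg0$, with $|\beta'|\,\sup|\tau_k|<1$ for all $k$. Then
\begin{equation}
\Lambda_{k,s}(t,x):=\big(t-s\,\beta(t)\,\tau_k(x),x\big)
\end{equation}
lies in $\DD$ for $s\in[0,1]$. The homotopy $\Phi_k\circ\Lambda_{k,s}$ ends in $\CC(\Sigma)$ and is constant wherever $\tau_k=0$. Thus $\CC(\Sigma)\to\DD$ is a weak equivalence. The last claim holds because $\Lambda_{k,1}$ preserves the oriented vertical lines.
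\end{proof}

\begin{theo}\label{theo:perturbations}
Let $g\in\GG(M)$ and let $\Sigma$ be a smooth space-like Cauchy surface of $g$. Then $\PP(M,g)$ is weakly equivalent to $\CC(\Sigma)$.
\end{theo}
\begin{proof}
By Lemma \ref{lem:V}, it suffices to verify the hypotheses of Lemma \ref{lem:choices} for
\begin{equation}
E':=\big\{(g',X)\in\PP(M,g)\times\VV\,:\,X\text{ is future time-like for }g'\big\}\quad.
\end{equation}
This condition is open once a common compact support is fixed.

{\em Fiber over $g'$:} The future time-like vector fields of $g'$ which equal $\partial_t$ outside a compact set form a non-empty convex set. They all belong to $\VV$. Indeed, their orbits are inextensible time-like curves of $g'$, so they leave every compact set for good and are vertical lines from then on.

{\em The fiber over $X$ is non-empty:} By Lemma \ref{lem:V}, $X$ is a positive multiple of $\Phi_\ast\partial_t$ for some $\Phi\in\CC(\Sigma)$. The function $t':=t\circ\Phi^{-1}$ satisfies $\dd t'(X)>0$, and $(t',X)=(t,\partial_t)$ outside a compact set $K$. Choose a metric $g_1$ for which $t'$ is temporal and $X$ is future time-like. Let $\chi:M\to[0,1]$ be compactly supported and equal to $1$ near $K$. By Lemma \ref{lem:temporal} (i), $g':=\chi\,g_1+(1-\chi)\,g$ is a metric with the same two properties. By Lemma \ref{lem:temporal} (ii), it is globally hyperbolic.

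{\em The fiber over $X$ is weakly contractible:} A compact family $g_k$ in this fiber agrees with $g$ outside a compact set. Lemma \ref{lem:cones} (iii) gives a metric $g_\ast\preceq g_k$, for all $k$, which agrees with $g$ outside a compact set and for which $X$ is future time-like. By Lemma \ref{lem:cones} (i), the linear homotopies to $g_\ast$ stay in the fiber.
\end{proof}

\section{\label{sec:classification}Classification theorem}
\subsection{Main result}
Every connected manifold with a globally hyperbolic metric is a product $\bbR\times\Sigma$. Theorems \ref{theo:compact}, \ref{theo:noncompact} and \ref{theo:perturbations} therefore cover all cases.

\begin{theo}\label{theo:main}
Let $\Sigma$ be a connected manifold without boundary of dimension $\geq1$, and let $M=\bbR\times\Sigma$.
\begin{itemize}
\item[(i)] If $\Sigma$ is non-compact, then $\GG(M)$ is weakly equivalent to the space of unit vector fields on $M$. In particular, it is path connected.
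\item[(ii)] If $\Sigma$ is compact, then $\GG(M)$ is the disjoint union of two copies of $\GG^+(M)$, and
\begin{equation}
\GG^+(M)\,\simeq\,\coprod_{[W]\in\Inv(\Sigma)}BC(\partial_+W)\quad,
\end{equation}
where $\partial_+W$ is the outgoing boundary of $W$ and $\simeq$ denotes weak equivalence.
\item[(iii)] For every $g\in\GG(M)$ with smooth space-like Cauchy surface $S$, we have $\PP(M,g)\simeq\CC(S)$.
\end{itemize}
\end{theo}

Path connectedness in (i) follows from the first paragraph of the proof of Lemma \ref{lem:flowbox}.

\begin{cor}\label{cor:Wh}
If $\Sigma$ is closed and $\dim\Sigma\geq5$, then $\pi_0\GG^+(\bbR\times\Sigma)\cong\Wh(\pi_1\Sigma)$.
\end{cor}

\begin{rem}
So $\GG^+(\bbR\times\Sigma)$ is connected for such $\Sigma$ if $\pi_1\Sigma$ is trivial. It has infinitely many components for $\Sigma=L(5,1)\times S^2$, because $\Wh(\bbZ/5)\cong\bbZ$. For $j\geq1$ and $\dim\Sigma$ large compared to $j$, the theorems of Igusa \cite{Igusa} and of Waldhausen, Jahren and Rognes \cite{WJR} identify $\pi_{j-1}C(\Sigma)$ with $\pi_{j+1}$ of the smooth Whitehead space of $\Sigma$. In this range, $\pi_j\GG(\bbR\times\Sigma)$, based at a product metric, is thus computed by the algebraic $K$-theory of $\Sigma$.
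\end{rem}

\subsection{Paracausal deformations}
Following \cite{MMV}, two globally hyperbolic metrics are {\em paracausally related} if they are the ends of a finite chain in $\GG(M)$ whose consecutive members are comparable under $\preceq$. By Lemma \ref{lem:cones} (i), such a chain gives a path in $\GG(M)$. By Lemma \ref{lem:cones} (iii), globally hyperbolic metrics with a common future time-like vector field are paracausally related.

\begin{propo}\label{propo:paracausal}
\begin{itemize}
\item[(i)] Two elements of $\PP(M,g)$ are joined by a chain in $\PP(M,g)$ if and only if they lie in the same path component. The resulting classes are in bijection with $\pi_0\CC(\Sigma)$, for $\Sigma$ a smooth space-like Cauchy surface of $g$.
\item[(ii)] If $\Sigma$ is closed, the closures of the paracausal classes in $\GG(\bbR\times\Sigma)$ are precisely the path components. Those in $\GG^+(\bbR\times\Sigma)$ are in bijection with $\Inv(\Sigma)$.
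\end{itemize}
\end{propo}
\begin{proof}
(i): A chain gives a path. Conversely, a path has a common compact support. It can therefore be subdivided such that consecutive metrics share a future time-like vector field. Insert a common refinement from Lemma \ref{lem:cones} (iii) between them. The bijection comes from Theorem \ref{theo:perturbations}.

(ii): By Theorem \ref{theo:compact}, the path components are open and hence closed. So each contains the closure of every class that it meets. Now let $g$ and $g'$ lie in one component, say of $\GG^+(M)$, and let $K\subset M$ be compact. We construct a metric related to $g$ which equals $g'$ on $K$.

By (i), we may replace $g$ by its pushforward under any compactly supported isotopy. By Proposition \ref{propo:GS} and isotopy extension, we may thus assume that $g$ and $g'$ share a space-like Cauchy surface $S$. Choose splittings $\Phi,\Phi':\bbR\times S\to M$ for $g$ and $g'$ which extend the inclusion of $S$, and choose $T$ with $K\subseteq\Phi'([-T,T]\times S)$. The proof of Lemma \ref{lem:zoom} gives a smooth path of diffeomorphisms from $\Phi$ to $\Phi'$. Using isotopy extension again, we may assume that $\Phi=\Phi'$ on $[-T-1,T+1]\times S$.

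In the coordinates $\Phi$, the function $t$ is then temporal and $\partial_t$ is future time-like for both metrics on this slab. Let $\chi:M\to[0,1]$ be supported in the slab and equal to $1$ on $K$. By Lemma \ref{lem:temporal}, the metric $\chi\,g'+(1-\chi)\,g$ is globally hyperbolic. It equals $g'$ on $K$ and shares the future time-like vector field $\partial_t$ with $g$.
\end{proof}

\begin{rem}\label{rem:winding}
The closure in (ii) cannot be omitted in dimension two. On the flat cylinder $\bbR\times S^1$, choose a small round disk $D_j\subset(j,j+1)\times S^1$ for each integer $j\geq1$. For $c>0$, let $\psi_c$ be the identity outside these disks. In polar coordinates on $D_j$, let it be $(r,\vartheta)\mapsto(r,\vartheta+\omega_j(r))$, where $\omega_j=2\pi\lfloor cj\rfloor$ near the center and $\omega_j=0$ near the boundary. The pushforwards $g_c$ of the flat metric share the Cauchy surface $t=0$, so they lie in one component.

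The continuous angle function of the time-like vector field $\psi_{c\ast}\partial_t$ is $0$ outside the disks and $2\pi\lfloor cj\rfloor$ at the center of $D_j$. Two future time-like vectors of one metric enclose an angle less than $\pi$, so a finite chain changes this function by a bounded amount. Hence no two of the $g_c$ are paracausally related. We do not know whether paracausal classes can fail to be closed for compact $\Sigma$ of dimension $\geq 2$.
\end{rem}

\subsection{Example: Spacetimes of dimension at most four}
For non-compact orientable $3$-manifolds $\Sigma$ the tangent bundle is trivial, so Theorem \ref{theo:main} (i) gives $\GG(\bbR\times\Sigma)\simeq\mathrm{Map}(\Sigma,S^3)$. For the other two cases we use the following results.
\begin{itemize}
\item[(a)] The groups $\Diff_\partial(D^m)$, for $m\leq3$, and $\Diff_\partial(S^1\times D^2)$ are contractible, and $\Diff(S^m)\simeq O(m+1)$ for $m\leq 3$ (Smale \cite{Smale}, Hatcher \cite{Hatcher}).
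\item[(b)] $\pi_1\Diff_\partial(D^4)\otimes\bbQ\neq0$ (Watanabe \cite{Watanabe}).
\item[(c)] $\pi_0\Diff_\partial(S^1\times D^3)$ is not finitely generated (Budney and Gabai \cite{BG}).
\end{itemize}

\begin{cor}\label{cor:Minkowski}
Let $\eta$ denote the standard flat metric. The space $\PP(\bbR^n,\eta)$ is weakly contractible for $n=2,3$, while
\begin{equation}
\PP(\bbR^4,\eta)\simeq\Diff_\partial(D^4)\quad,\qquad\PP(\bbR\times S^1\times\bbR^2,\eta)\simeq\Diff_\partial(S^1\times D^3)\quad.
\end{equation}
The first of these two spaces has infinite fundamental group, and the second has infinitely many path components.
\end{cor}
\begin{proof}
Combine Theorem \ref{theo:perturbations} with the fiber sequence \eqref{eqn:Cfibration}, for $N=D^{n-1}$ and $N=S^1\times D^2$, and apply (a), (b) and (c).
\end{proof}

The space of {\em all} compactly supported Lorentzian perturbations of $(\bbR^4,\eta)$ is weakly equivalent to $\Omega^4S^3$, whose fundamental group is $\pi_5(S^3)\cong\bbZ/2$. So there are loops of globally hyperbolic perturbations of Minkowski spacetime which can be contracted through compactly supported Lorentzian perturbations, but not through globally hyperbolic ones.

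\begin{cor}\label{cor:spheres}
The space $\GG^+(\bbR\times S^m)$ is weakly contractible for $m=1,2$. For $m=3$ and any base point,
\begin{equation}
\pi_{j+1}\,\GG^+(\bbR\times S^3)\,\cong\,\pi_j\,\Diff_\partial(D^4)\quad,\qquad j\geq0\quad.
\end{equation}
Moreover, $\GG^+(\bbR\times S^3)$ is path connected if and only if the smooth Schoenflies conjecture holds in dimension four, i.e.\ every smoothly embedded $3$-sphere in $\bbR^4$ bounds a smooth $4$-disk.
\end{cor}
\begin{proof}
Let $m\leq3$. Each splitting hypersurface is homotopy equivalent to $S^m$ and hence diffeomorphic to it, by Perelman's theorem \cite{MT} if $m=3$. So every component is weakly equivalent to $BC(S^m)$.

Restriction to a small concentric disk maps $\Diff(D^{m+1})$ to a space of embeddings that is equivalent to $O(m+1)$, with fiber equivalent to $C(S^m)$. Restriction to the boundary maps it to $\Diff(S^m)\simeq O(m+1)$, with fiber $\Diff_\partial(D^{m+1})$. Both maps are equivalences on the subgroup $O(m+1)$. Hence
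\begin{equation}
C(S^m)\,\simeq\,\Diff(D^{m+1})/O(m+1)\,\simeq\,\Diff_\partial(D^{m+1})\quad,
\end{equation}
which determines the homotopy groups of the components.

To count components, identify $\overline M$ with the complement of the open unit disk in $\bbR^{m+1}$. For $S\in\Spl(M)$, the region bounded by $S$ is $D^{m+1}\cup W_S$. By uniqueness of embedded disks up to isotopy and reflection, this region is a smooth disk if and only if $W_S$ is a product. Conversely, any smooth $m$-sphere in $\bbR^{m+1}$ can be translated and dilated so as to surround the unit disk. It is then splitting. Indeed, by the theorem of Mazur \cite{Mazur,Stallings}, each of its closed complementary regions in $S^{m+1}$ becomes diffeomorphic to $[0,\infty)\times S^m$ once an interior point is removed. By Theorem \ref{theo:compact}, path connectedness is thus equivalent to the smooth Schoenflies property in dimension $m+1$. This property is classical for $m=1,2$.
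\end{proof}

In particular, (b) implies that the component of the Einstein static universe in $\GG(\bbR\times S^3)$ has infinite second homotopy group.

\end{document}
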